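\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\HH{\mathbb{H}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{exa}[lem]{Example}
\newtheorem{defn}[lem]{Definition}
\newtheorem{assu}{Assumption}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\title{Lyapunov exponents and the uniformization of variations of Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

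\begin{abstract}
The sum of the first $r$ Lyapunov exponents of a variation of Hodge structure over a curve is at least the normalized degree of its Hodge subbundle of rank $r$. For Zariski dense symplectic monodromy, we determine when equality holds in two situations: for the middle Hodge subbundle in type $(1,1,1,1)$, and for all Hodge subbundles, in any rank and odd weight, if there is a conifold point. Outside weight one, equality forces the Hodge numbers to be $(g-1,1,1,g-1)$ and the middle Kodaira--Spencer map to be an isomorphism over the normalized image of the period map. This gives a converse to theorems of Filip and of Yu and Zhang. We deduce the list of the Zariski dense symplectic hypergeometric equations that satisfy the equality.
\end{abstract}

\section*{Introduction}

Let $X$ be a hyperbolic Riemann surface of finite type, of Euler characteristic $-\chi$, carrying a polarized real variation of Hodge structure of odd weight and rank $2g$. Along a typical geodesic, or a typical Brownian path, flat sections grow at exponential rates $\lambda_1\geq\dots\geq\lambda_{2g}$. If $F$ is a step of the Hodge filtration and $r$ is its rank, then
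\begin{equation}\label{eq:ineq}
\lambda_1+\dots+\lambda_r\ \geq\ \frac{2\deg F}{\chi}.
\end{equation}
This inequality is due to Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ}. In weight one it is an equality, the formula of Kontsevich and Forni \cite{KZ,For}. In higher weight, Kontsevich found numerically that equality holds for exactly seven of the fourteen hypergeometric families of Calabi--Yau threefolds, those whose monodromy was shown to be thin in \cite{BT}. The problem of understanding the equality case was then posed in \cite{EKMZ}.

Daniel and Deroin \cite{DD} gave a dynamical criterion over a compact K\"ahler base: equality means that the limit set of the monodromy stays transverse to $F$. They pointed to the seven thin families as the main challenge. It was met by Filip \cite{Fil}, who proved the equality for $F^2$ in type $(1,1,1,1)$ whenever the middle Kodaira--Spencer map
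\begin{equation}\label{eq:theta}
\theta: E^{2,1}\longrightarrow E^{1,2}\otimes K_X
\end{equation}
is an isomorphism, in the logarithmic sense at the punctures. We call such variations \emph{uniformizing}. Recently, Yu and Zhang \cite{YZ} extended Filip's theorem to the Hodge numbers $(g-1,1,1,g-1)$; see also \cite{BDL} for the Anosov property of the monodromy. In the other direction, they showed that equality is incompatible with lattice monodromy outside the Hermitian cases, which settles the seven arithmetic families. A wide gap remains between this necessary condition and the sufficient one. Indeed, a variation with real coefficients need not have discrete monodromy at all, and a discrete group that is not a lattice may have no relation to the uniformization of a curve.

We show that the sufficient condition is necessary. Throughout, the monodromy is Zariski dense in the symplectic group. Our first main result (Theorem \ref{thm:main}) applies to every variation of type $(1,1,1,1)$ and says that
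\begin{equation}\label{eq:intro}
\lambda_1+\lambda_2=\frac{2\deg F^2}{\chi}
\quad\Longleftrightarrow\quad
\begin{array}{l}\text{on a finite cover of $X$, the variation is}\\ \text{the pullback of a uniformizing one.}\end{array}
\end{equation}
In particular, this one numerical identity implies that the monodromy group is discrete and is virtually the fundamental group of the normalized image of the period map.

Our second main result (Theorem \ref{thm:class}) holds in any rank and any odd weight, provided that there is a conifold point, that is, a degeneration of Picard--Lefschetz type. Equality holds in \eqref{eq:ineq} for a non-trivial step of the Hodge filtration if and only if this step is the middle one and either the weight is one, or the Hodge numbers are $(g-1,1,1,g-1)$ and the right-hand side of \eqref{eq:intro} is satisfied. Thus the known formulas are the only ones. For instance, all the inequalities are strict for the Dwork family in every odd dimension at least five. For symplectic hypergeometric equations of any rank, the criterion becomes an explicit condition on the exponents (Theorem \ref{thm:hyp}).

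The proof starts from the criterion of \cite{DD}. We show that a limit set which is stable under one projection onto the Lagrangians through a vector contains all these Lagrangians. This determines the Hodge numbers and controls the period map at infinity. We then prove that
\[
F^2(z)\cap\overline{F^2(w)}=0\qquad\text{for all points $z,w$ of the universal cover,}
\]
because the pairs violating this relation would form an algebraic correspondence carrying two different variations on one irreducible local system. Finally, a minimum principle in two variables improves this transversality to a reverse Cauchy--Schwarz inequality, which fails near a zero of $\theta$. The first step uses groups of projectivities, in the spirit of Kleiner and Leeb \cite{KL}. The last one is inspired by the two-point maximum principle for maximal surfaces in \cite{CTT}.

We do not treat even weights. Without a conifold point, we only treat the bundle $F^2$ in type $(1,1,1,1)$.

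\tableofcontents

\section{Wronskians without zeros}

This section translates the equality in \eqref{eq:ineq} into the non-vanishing of a holomorphic function, and draws a first consequence at the punctures.

\subsection{Variations and their exponents}

The surface $X$ is connected and has its complete metric of curvature $-4$, of area $\pi\chi/2$. Its universal cover is $\tilde X$. A \emph{variation} is a polarized real variation of Hodge structure of weight $2m-1$. We write $(V,\omega)$ for the symplectic space of its real flat sections on $\tilde X$, of dimension $2g$, and $G=\Sp(V)$. The monodromy group is $\Gamma\subset G$, the period map is $\Phi:\tilde X\to D$, and
\[
V_\C=\bigoplus_p E^p(z),\qquad F^p=\bigoplus_{j\geq p}E^j,\qquad \overline{E^p}=E^{2m-1-p}.
\]
The Hermitian form $q(x,y)=\pm i\,\omega(x,\bar y)$ is definite on each $E^p$, with alternating signs. We choose it to be negative on $E^m$. The Hodge norm at $z$ is $\|\cdot\|_z$, and $\perp$ always refers to $\omega$. Variations that differ by a Tate twist are identified.

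\begin{assu}
The group $\Gamma$ is Zariski dense in $G$.
\end{assu}

\begin{lem}\label{lem:span}
Let $R$ be an irreducible complex representation of $G$ and let $\mathcal S\subset\P(R)$ be non-empty and $\Gamma$-invariant. Then $\mathcal S$ is not contained in a finite union of hyperplanes. If $\mathcal S$ is compact, it has a \emph{spanning point}: a point none of whose neighborhoods in $\mathcal S$ lies in a hyperplane.
\end{lem}

\begin{proof}
The Zariski closure of a $\Gamma$-orbit is irreducible and $G$-invariant. It therefore lies in no hyperplane, and in no finite union of hyperplanes. The second assertion follows by taking a finite subcover.
\end{proof}

Fix $p\geq m$ such that $F=F^p$ has rank $r>0$. There is no loss in assuming $p\geq m$, since $F^{2m-p}=(F^p)^\perp$ gives the same inequality. Let $U\subset\Lambda^rV$ be the span of the Pl\"ucker vectors of isotropic $r$-planes. It is an absolutely irreducible representation of $G$, on which $\omega$ induces a non-degenerate bilinear form $\la\cdot,\cdot\ra$.

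The period map is Lipschitz. Hence, if $P_{z,w}$ denotes the identity map from $(U,\|\cdot\|_z)$ to $(U,\|\cdot\|_w)$, then $\log\|P_{z,w}\|=O(d(z,w))$. Let $M_{z,t}$ be the mean over the circle of center $z$ and radius $t$ in $\tilde X$, and let $\mu$ be the normalized area on $X$. The exponents of the geodesic flow satisfy
\begin{equation}\label{eq:lyap}
\lambda_1+\dots+\lambda_r=\lim_{t\to\infty}\frac1t\int_X M_{z,t}\big(\log\|P_{z,\cdot}\|\big)\,d\mu(z).
\end{equation}
In curvature $-4$ they coincide with the Brownian exponents of \cite{DD}; see \cite{YZ}. The degree of $F$ is the integral of the Chern form $c_1(F)$ of the Hodge metric. This form is bounded, and its integral is the parabolic degree \cite{Sim,EKMZ}.

\subsection{Zero-free vectors}

Let $\Omega:\tilde X\to U_\C$ be a holomorphic frame of $\det F$ and let $\eps=\Omega/\|\Omega\|$. For $u\in U_\C$ we put
\[
W_u=\la\Omega,u\ra,\qquad f_u=|\la\eps,u\ra|,
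\]
so that $f_u(z)\leq\|u\|_z$. By irreducibility, the \emph{Wronskian} $W_u$ vanishes identically only if $u=0$.

\begin{defn}
The vector $u$ is \emph{zero-free} if $W_u$ has no zero on $\tilde X$.
\end{defn}

By Hurwitz's theorem, the zero-free vectors define a closed $\Gamma$-invariant subset of $\P(U_\C)$. Let $n_u(z,s)$ be the number of zeros of $W_u$ in the ball $B(z,s)$. This ball has area $\pi\sinh^2s$ and perimeter $\pi\sinh 2s$. If $f_u(z)\neq0$, Jensen's formula reads
\begin{equation}\label{eq:jensen}
M_{z,t}(\log f_u)=\log f_u(z)+J(z,t)+\int_0^t\frac{2\,n_u(z,s)}{\sinh 2s}\,ds,
\end{equation}
where $J(z,t)=\int_0^t\frac{2}{\sinh 2s}\big(\int_{B(z,s)}c_1(F)\big)ds$. We have $J(z,t)=O(t)$ uniformly in $z$, and
\begin{equation}\label{eq:J}
\int_XJ(z,t)\,d\mu(z)=\frac{2\deg F}{\chi}\log\cosh t.
\end{equation}

The next statement is contained in \cite{DD} for compact $X$ and in \cite{YZ} in general; see also \cite{EKMZ,Cos}. We include a short proof.

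\begin{prop}\label{prop:zerofree}
If equality holds in \eqref{eq:ineq}, there is a zero-free vector.
\end{prop}

\begin{proof}
Suppose that there is none, and fix $z_0\in\tilde X$. By Hurwitz's theorem and the compactness of $\P(U_\C)$, there is $s_0$ such that every $W_u$ has a zero in $B(z_0,s_0)$. By equivariance, every $W_u$ has a zero in each translate of this ball under $\pi_1(X)$. These translates overlap with multiplicity at most some constant $C$, so
\[
n_u(z,s)\geq C^{-1}\,\#\{\gamma\in\pi_1(X):\gamma z_0\in B(z,s-s_0)\}.
\]
For $s>s_0$, the $\mu$-average of the right-hand side is $2\sinh^2(s-s_0)/(C\chi)$. Apply \eqref{eq:jensen} to $u=\overline{\eps(z)}$, for which $f_u(z)=1$ and $f_u(w)\leq\|P_{z,w}\|$. By \eqref{eq:lyap} and \eqref{eq:J}, the inequality \eqref{eq:ineq} is strict.
\end{proof}

\subsection{Behavior at a puncture}\label{sec:cusp}

Given a puncture, identify $\tilde X$ with the upper half-plane $\HH$ in such a way that $\Phi(t+1)=T\Phi(t)$, where $T$ is the local monodromy. Write $T=T_se^N$ for its Jordan decomposition. The eigenvalues of $T_s$ have modulus one. Complete $N$ to an $\mathfrak{sl}_2$-triple of $\mathfrak{sp}(V)$ commuting with $T_s$, with neutral element $H$ such that $[H,N]=-2N$.

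We use the following two forms of the orbit theorems of Schmid \cite{Sch}. They are proved without any hypothesis of quasi-unipotence in \cite{SS}.
\begin{itemize}
\item For $\Ima t$ large, a suitable frame of $\det F$ has a convergent expansion
\begin{equation}\label{eq:exp}
\Omega(t)=e^{tN}\sum_{\alpha}e^{2\pi i\alpha t}\,\Omega_\alpha,\qquad\Omega_0\neq0,
\end{equation}
where $\alpha\geq0$ runs over finitely many progressions of step $1$.
\item As $y\to\infty$, the maps $t\mapsto y^{H/2}\Phi(yt)$ converge locally uniformly to a horizontal map $\Phi_\infty:\HH\to D$ of the form $\Phi_\infty(t)=e^{tN}\hat F^\bullet$. The isotypic components of $V$ under $\mathfrak{sl}_2$ are Hodge substructures of every $\Phi_\infty(t)$.
\end{itemize}
We call $\Phi_\infty$ the \emph{model} of the puncture and give the index $\infty$ to the objects attached to it. The line $\det F_\infty(t)$ is spanned by $e^{tN}\hat\Omega$, where $\hat\Omega$ is the non-zero component of $\Omega_0$ of highest $H$-weight.

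\begin{lem}\label{lem:cusp}
Assume that there is a zero-free vector and that $N\neq0$. Let $d\geq1$ be the largest integer such that $N^d\neq0$ on $U$. Then $N^d\hat\Omega\neq0$. In particular, $F_\infty$ is not constant.
\end{lem}

\begin{proof}
By Lemma \ref{lem:span}, there is a zero-free $u$ with $\la\Omega_0,u\ra\neq0$ and $N^du\neq0$. Write
\[
W_u(t)=\sum_\alpha e^{2\pi i\alpha t}Q_\alpha(t),\qquad Q_\alpha(t)=\la e^{tN}\Omega_\alpha,u\ra,
\]
and let $c_\alpha t^{d_\alpha}$ be the leading term of each non-zero $Q_\alpha$. We have $Q_0\neq0$. Since $W_{N^du}\not\equiv0$, some $d_\alpha$ equals $d$.

Suppose that $d_0<d$. Then $\sigma=\max_{\alpha>0}(d_\alpha-d_0)/\alpha$ is positive. Let $j\to\infty$ along integers such that $e^{2\pi i\alpha j}\to1$ for all $\alpha$. Locally uniformly in $s\in\C$,
\[
j^{-d_0}\,W_u\Big(j+\frac{i\sigma}{2\pi}\log j+s\Big)\longrightarrow\sum_{d_\alpha-d_0=\sigma\alpha}c_\alpha e^{2\pi i\alpha s}.
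\]
The limit is a finite sum of at least two distinct exponentials, so it has a zero by Hadamard's factorization theorem. This contradicts Hurwitz's theorem. Hence $N^d\Omega_0\neq0$. As $d$ is the highest weight of $U$, the vector $\hat\Omega$ has weight $d$ and $N^d\hat\Omega=N^d\Omega_0$.
\end{proof}

\section{Limit sets and conifold points}

We show here that a conifold point makes the limit set very large, and we deduce the possible Hodge numbers.

\subsection{Free vectors}

In this subsection, $F=F^m$ is the middle step and $g\geq2$. Let $\Lambda$ be the set of real Lagrangians $L$ such that $L_\C\cap F(z)=0$ for all $z$, that is, whose Pl\"ucker vector is zero-free. It is closed and $\Gamma$-invariant.

We assume that there is a zero-free vector. Then $\Lambda$ is non-empty. Indeed, $\Gamma$ contains a loxodromic element \cite{BL}, whose attracting point in $\P(U_\C)$ is a real Lagrangian, and by Lemma \ref{lem:span} some zero-free vector lies outside its repelling hyperplane.

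\begin{defn}
A non-zero vector $v\in V$ is \emph{free} if $\Lambda$ contains every real Lagrangian through $v$.
\end{defn}

\begin{lem}\label{lem:definite}
If all the real Lagrangians through $v$ are transverse to $F(z)$, then $q$ is definite on the $(g-1)$-dimensional space $F(z)\cap v^\perp$.
\end{lem}

\begin{proof}
The dimension is $g-1$ because $F(z)=F(z)^\perp$ contains no real line. If $x\in F(z)\cap v^\perp$ and $q(x,x)=0$, then $v$, $\Rea x$ and $\Ima x$ lie in a common real Lagrangian. Hence $x=0$.
\end{proof}

For a free vector, the sign of $q$ on $F(z)\cap v^\perp$ does not depend on $z$. We call it the \emph{sign} of $v$. A non-zero limit of free vectors of a given sign is free, with the same sign.

The \emph{projection} of a real Lagrangian $L$ to $v$ is the Lagrangian
\[
\pr_v(L)=\R v+(L\cap v^\perp).
\]

\begin{prop}\label{prop:proj}
If $\pr_v(\Lambda)\subset\Lambda$, then $v$ is free.
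\end{prop}

\begin{proof}
Let $\mathcal O\subset\P(V)$ be the closure of $\Gamma[v]$. For $[x]\in\mathcal O$ we have $\pr_x(\Lambda)\subset\Lambda$, since $\pr_x(L)$ is continuous in $x\notin L$ and equals $L$ for $x\in L$. So the set $\Lambda_x=\{L\in\Lambda:x\in L\}$ is non-empty. If $[x],[x']\in\mathcal O$ and $\omega(x,x')\neq0$, then $\pr_{x'}$ is a bijection from $\Lambda_x$ to $\Lambda_{x'}$, with inverse $\pr_x$.

By Lemma \ref{lem:span}, there are a spanning point $[v_*]$ of $\mathcal O$ and a point $[v']\in\mathcal O$ such that $v,v',v_*$ are pairwise non-orthogonal. Normalize $\omega(v,v')=1$ and put $V'=\{v,v'\}^\perp$. We view $\Lambda_v$ as a closed set of Lagrangians of $V'$. Its stabilizer $G'$ in $\Sp(V')$ is a closed subgroup.

Let $[v'']\in\mathcal O$ be orthogonal neither to $v$ nor to $v'$, and write $v''=v'+cv+y$ with $y\in V'$ and $c\neq0$. For $x\in V'$ put $s=\omega(x,y)/c$. Then $x+sv'$ is orthogonal to $v''$, and $x+sv'-sv''=x-sy-scv$ is orthogonal to $v$. Therefore the bijection $\pr_v\circ\pr_{v''}\circ\pr_{v'}$ of $\Lambda_v$ is induced by the transvection
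\[
\tau_{v''}:x\longmapsto x-c^{-1}\omega(x,y)\,y,
\]
which thus belongs to $G'$.

Since $\mathcal O$ is Zariski dense in $\P(V)$, the Zariski closure of $G'$ contains all transvections, and is $\Sp(V')$. Moreover, $\tau_{v''}$ depends continuously on $[v'']$ near $[v_*]$, and each level set of this map lies in a hyperplane. As $[v_*]$ is a spanning point, $G'$ is not discrete. Its Lie algebra is then a non-zero ideal of $\mathfrak{sp}(V')$. So $G'=\Sp(V')$, which is transitive on Lagrangians.
\end{proof}

\subsection{The Hodge numbers}

\begin{defn}
A \emph{conifold point} is a puncture at which $N$ has rank one.
\end{defn}

This is the case when the local monodromy is a transvection.

\begin{thm}\label{thm:numbers}
Assume that there is a conifold point, and a zero-free vector for some $F^p\neq0$ with $p\geq m$. Then $p=m$, and the variation has either weight one, or weight three and Hodge numbers $(g-1,1,1,g-1)$. In the second case, the image of $N$ is spanned by a free vector of positive sign.
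\end{thm}

\begin{proof}
Under $\mathfrak{sl}_2$ we have $V=V_1\oplus V_0$, where $V_1$ is the standard representation and $V_0=V_1^\perp$ is trivial. The model is constant on $V_0$. It is not constant on $V_1$, since $e^N$ cannot preserve a norm there. By horizontality, $V_1$ has Hodge indices $m$ and $m-1$. So $F^p_\infty$ is constant for $p>m$, and Lemma \ref{lem:cusp} gives $p=m$. We may now assume that $g\geq2$.

Let $v\in V_1$ span the image of $N$. If $u$ is a Pl\"ucker vector of $L\in\Lambda$ and $v\notin L$, then $Nu$ is a Pl\"ucker vector of $\pr_v(L)$, and $N^2u=0$. Hence $T^ju/j\to Nu$ along a sequence such that $T_s^j\to1$. By Proposition \ref{prop:proj}, $v$ is free.

The line $\R v$ is fixed by $y^{H/2}$. Passing to the limit in Lemma \ref{lem:definite}, we find that $q$ is semi-definite, with the sign of $v$, on
\[
F^m_\infty\cap v^\perp=\bigoplus_{j\geq m}E^j_\infty\cap V_{0,\C}.
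\]
If $h^j$ is the rank of $E^j$, the summands have dimensions $h^m-1,h^{m+1},h^{m+2},\dots$ and signs $-,+,-,\dots$ So either $h^{m+1}=0$, or $v$ has positive sign, $h^m=1$ and $h^{m+2}=0$. Finally, if $h^j=0$ for some $j\geq m$, then $F^{j+1}$ is flat and hence zero.
\end{proof}

\section{Variations of type $(g-1,1,1,g-1)$}

In this section and the next, the weight is three, the Hodge numbers are $(g-1,1,1,g-1)$ with $g\geq2$, and $F=F^2$. We state the criterion of equality, set up a compactness argument, and prove the known direction of the criterion.

\subsection{The criterion}

Let $\|\theta\|$ be the norm of the map \eqref{eq:theta} for the Hodge and hyperbolic metrics.

\begin{defn}
The variation is \emph{uniformizing} if $\inf_X\|\theta\|>0$.
\end{defn}

In a local coordinate, $|\theta|^2=-\partial_z\partial_{\bar z}\log\|\Omega\|^2$. By \eqref{eq:exp}, near a puncture $\|\Omega\|^2$ is a non-zero polynomial in $\Ima t$, up to exponentially small terms. So either $\|\theta\|$ has a positive limit at the puncture, which happens exactly when $\theta_\infty\neq0$, or it decays exponentially in $\Ima t$. Thus a variation is uniformizing if and only if $\theta$ is an isomorphism of parabolic line bundles. This is Assumption A of \cite{Fil}, in the form used in \cite{YZ}.

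\begin{thm}\label{thm:main}
Assume that $g=2$, or that there is a conifold point. The following are equivalent.
\begin{enumerate}
\item[(i)] $\lambda_1+\dots+\lambda_g=2\deg F/\chi$.
\item[(ii)] There is a zero-free vector.
\item[(iii)] $F(z)\cap\overline{F(w)}=0$ for all $z,w\in\tilde X$.
\item[(iv)] On a finite unramified cover $X_0$ of $X$, the variation is the pullback, by a holomorphic map $X_0\to Y$, of a uniformizing variation on a hyperbolic surface $Y$ of finite type.
\end{enumerate}
\end{thm}

Proposition \ref{prop:zerofree} shows that (i) implies (ii). Condition (iii) also implies (ii), since it says that every $\overline{\Omega(w)}$ is zero-free. That (iv) implies (i) is due to Filip for $g=2$ and to Yu and Zhang in general; a proof is recalled in Subsection \ref{sec:suff}. The new part is that (ii) implies (iii) and (iv). It occupies Section \ref{sec:converse}.

We will use the Lagrangian $E^+=E^3\oplus E^1$, on which $q$ is positive. Let $\eps^+$ be a unit vector of $\det E^+$. By Griffiths transversality,
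\begin{equation}\label{eq:der}
\Omega'=\big(\partial_z\log\|\Omega\|^2\big)\,\Omega+\theta\,\|\Omega\|\,\eps^+,
\end{equation}
where $\theta$ is written in suitable unit frames. A real Lagrangian is transverse to $E^+$, because $q$ vanishes on it. It follows that, for any variation of our type on a disk,
\begin{equation}\label{eq:nonzero}
\theta\not\equiv0\quad\Longrightarrow\quad W_u\not\equiv0\ \text{ for the Pl\"ucker vector $u$ of any real Lagrangian.}
\end{equation}

The stabilizer of $E^+$ in $G$ is a maximal compact subgroup. Let $\phi\in G$ have singular values $e^{\pm\mu_1},\dots,e^{\pm\mu_g}$ for the Hodge norm, with $\mu_1\geq\dots\geq\mu_g\geq0$, and let $\|\phi\|_U=e^{\mu_1+\dots+\mu_g}$ be its norm on $U$. The Cartan decomposition gives
\begin{equation}\label{eq:cosh}
|\la\eps^+,\phi\,\overline{\eps^+}\ra|=\prod_j\cosh\mu_j\ \geq\ \max\big(1,\,2^{-g}\|\phi\|_U\big).
\end{equation}

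\subsection{Limit variations}\label{sec:limits}

Let $Y$ be a hyperbolic surface of finite type carrying a variation of our type, with Zariski dense monodromy $\rho:\pi_1(Y)\to\Gamma$. We impose the following condition.

\begin{assu}\label{as:cusp}
At every puncture of $Y$, the model satisfies $\theta_\infty\neq0$.
\end{assu}

Let $(z_n)$ be a sequence in $\tilde Y$. After extraction, there are isomorphisms $\iota_n:\HH\to\tilde Y$, elements $h_n\in G$ and points $\zeta_n\to\zeta_0$ of $\HH$ such that
\[
z_n=\iota_n(\zeta_n),\qquad h_n^{-1}\,\Phi\circ\iota_n\longrightarrow\Phi_\infty\quad\text{locally uniformly}.
\]
Indeed, we may assume that one of the following two cases occurs, with $\gamma_n\in\pi_1(Y)$.
\begin{itemize}
\item \emph{Thick case:} $z_n=\gamma_n\zeta_n$ and $\zeta_n$ converges. We take $\iota_n=\gamma_n$, $h_n=\rho(\gamma_n)$ and $\Phi_\infty=\Phi$.
\item \emph{Cuspidal case:} $z_n=\gamma_n(x_n+iy_n)$ in the coordinate of a puncture, with $|x_n|\leq1$ and $y_n\to\infty$. We take $\iota_n(t)=\gamma_n(y_nt)$ and $h_n=\rho(\gamma_n)\,y_n^{-H/2}$. Then $\Phi_\infty$ is the model of the puncture.
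\end{itemize}
We call the $h_n$ \emph{frames} along $(z_n)$. In both cases $\theta_\infty\not\equiv0$. For $R=V$ or $U$, let $R^{\mathrm{top}}$ be $R$ in the thick case, and the isotypic component of largest highest weight in the cuspidal case.

\begin{lem}\label{lem:limits}
\begin{enumerate}
\item[(a)] Any limit of Lagrangians $h_n^{-1}L_n$, with $L_n\in\Lambda$, is transverse to $F_\infty(\zeta)$ for all $\zeta$.
\item[(b)] Let $\mathcal S\subset R$ be a non-zero $\Gamma$-invariant cone. The limits of the convergent sequences $h_n^{-1}s_n$, with $s_n\in\mathcal S$, span a subspace containing $R^{\mathrm{top}}$.
\item[(c)] $V^{\mathrm{top}}_\C$ contains $E^2_\infty$.
\item[(d)] If $g=2$ and $Y$ has no conifold point, then $V^{\mathrm{top}}=V$, $U^{\mathrm{top}}=U$, and the lines $\det F_\infty(\zeta)$ span $U_\C$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (a) follows from \eqref{eq:nonzero} and Hurwitz's theorem. The others are clear in the thick case, so we consider the cuspidal one.

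Let $d$ be the highest weight of $R$. Take $s\in\mathcal S$, with component $s_d$ of weight $d$, and $\sigma\in\R$. The return times of $T_s$ to any neighborhood of the identity have bounded gaps. So there are integers $j_n$ with $j_n/y_n\to\sigma$ and $T_s^{j_n}\to1$. Then
\[
h_n^{-1}\big(y_n^{-d/2}\rho(\gamma_n)T^{j_n}s\big)=T_s^{j_n}\,e^{(j_n/y_n)N}\,y_n^{(H-d)/2}s\longrightarrow e^{\sigma N}s_d.
\]
Since $\mathcal S$ spans $R$, these vectors span $R^{\mathrm{top}}$. This is (b).

The model is not constant on $V^{\mathrm{top}}$, since $N\neq0$ there. So this real substructure has two consecutive Hodge indices. It therefore contains one of the conjugate lines $E^2_\infty$, $E^1_\infty$, and hence both. This is (c).

Let $g=2$. If $E^3_\infty$ were constant, $N$ would vanish on $E^3_\infty\oplus E^0_\infty$ and would have rank one. So under the hypothesis of (d), the three Kodaira--Spencer maps of the model are non-zero. A generator $e^{tN}x$ of $E^3_\infty$ and its first three derivatives are then generically independent, and $N^3\neq0$. Thus $V$ and $U$ are the irreducible representations of dimensions $4$ and $5$. The Lagrangian $F_\infty$ is spanned by $e^{tN}x$ and $e^{tN}Nx$, and $N^4(x\wedge Nx)=2N^2x\wedge N^3x\neq0$. This gives (d).
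\end{proof}

\subsection{Uniformizing variations satisfy the equality}\label{sec:suff}

We prove that (iv) implies (i), following the gradient method of \cite{Fil}. The conformal metric $|\theta|^2|dz|^2$ on $\tilde Y$ is complete. Fix $z\in\tilde Y$ and let $u=\overline{\eps^+(z)}$. By \eqref{eq:der} and \eqref{eq:cosh}, outside the zeros of $f_u$ we have
\[
|df_u|=|\la\eps^+,u\ra|\geq1
\]
in this metric. So the descending gradient line from a point $w$ has length at most $f_u(w)$, and ends at a zero of $f_u$. The zeros are isolated, and a line starting near one of them is short and must end there. The basins of the zeros are therefore open, and there is only one zero. This zero is $z$, because $\overline{E^+(z)}\cap F(z)=E^2(z)$. Letting $z$ go to infinity in $\tilde Y$, we obtain a zero-free vector by Hurwitz's theorem.

\begin{rem}\label{rem:faithful}
The argument shows that $\Phi(z)$ determines $z$. In particular, the monodromy representation of a uniformizing variation is faithful.
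\end{rem}

Now let $u$ be a Pl\"ucker vector of an element of $\Lambda$. By Lemma \ref{lem:limits}(a), the ratio $f_u(w)/\|u\|_w$ is bounded below on $\tilde Y$, and hence on $\tilde X$. Formula \eqref{eq:jensen} gives $M_{z,t}(\log\|u\|)=J(z,t)+O(1)$ for each $z\in\tilde X$. By \eqref{eq:J} and dominated convergence, it remains to see that $u$ grows at the top rate $\lambda_1+\dots+\lambda_g$ along almost every ray.

For almost every $\xi\in\partial\tilde X$, the vectors that do not grow at this rate towards $\xi$ form a proper subspace $S(\xi)\subset U$, by Oseledets' theorem. If the claim fails, choose a non-zero subspace $R$ of maximal dimension such that $B_R=\{\xi:R\subset S(\xi)\}$ has positive measure. The sets $B_{\gamma R}$ attached to distinct translates of $R$ are disjoint up to null sets. By ergodicity of the geodesic flow, the union of the squares $B_{\gamma R}\times B_{\gamma R}$ has full measure. So there is only one translate, which contradicts irreducibility. This proves (i).

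The last two paragraphs also give the formula of Kontsevich and Forni in weight one, where all real Lagrangians are uniformly transverse to $F$.

\section{From the equality to uniformization}\label{sec:converse}

We keep the hypotheses of Theorem \ref{thm:main} and assume that there is a zero-free vector. We first construct $Y$, then study pairs of points on its monodromy cover.

\subsection{The period curve}\label{sec:period}

The group $\Gamma$ is discrete. Otherwise the Lie algebra of its closure would be a non-zero ideal, so $\Gamma$ would be dense and $\Lambda$ would contain all real Lagrangians. But $F(z)$ contains a vector $x\neq0$ with $q(x,x)=0$, and $\Rea x$, $\Ima x$ lie in a real Lagrangian.

By Selberg's lemma, $\Gamma$ has a torsion-free normal subgroup $\Gamma_0$ of finite index. Let $X_0$ be the corresponding cover of $X$, and let $X_0'$ be obtained by filling in the punctures of $X_0$ with trivial monodromy. The period map extends to a proper map $X_0'\to\Gamma_0\backslash D$, by a theorem of Griffiths \cite{Gri}. Only discreteness is needed for this. If a sequence tending to a remaining puncture had bounded image, conjugates in $\Gamma_0$ of its monodromy would move points of a compact set arbitrarily little, and one of them would have a fixed point.

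Let $Y$ be the normalization of the image. The map $X_0'\to Y$ is finite, so $Y$ has finite type. It carries a non-constant variation with monodromy group $\Gamma_0$, and is therefore hyperbolic. Let $\hat Y\to Y$ be the connected cover with group $\Gamma_0$. Then
\[
\Phi:\hat Y\longrightarrow D\quad\text{is proper and generically injective.}
\]

\begin{lem}
The variation on $Y$ has a zero-free vector and satisfies Assumption \ref{as:cusp}.
\end{lem}

\begin{proof}
The image of $\tilde X$ in $\hat Y$ is the complement of a discrete set. Let $[u]$ be a spanning point of the set of lines that are zero-free on $\tilde X$. If $W_u$ vanished at a point $y$ of this discrete set, the Wronskians of all nearby zero-free vectors would have a zero near $y$, and hence at $y$. These vectors would lie in a hyperplane. So $u$ is zero-free on $\hat Y$.

The monodromy at a puncture of $Y$ has infinite order. Since $\Gamma_0$ is discrete, $N\neq0$, and Lemma \ref{lem:cusp} applies.
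\end{proof}

If $X$ has a conifold point, so does $Y$. From now on, $\Lambda$ and free vectors refer to $Y$.

\subsection{Accumulation points}

\begin{prop}\label{prop:acc}
Let $(z_n)$ leave every compact subset of $\hat Y$ and suppose that $F(z_n)\to P$. Then $\bar P\cap F(w)=0$ for all $w\in\hat Y$.
\end{prop}

Lift the sequence to $\tilde Y$ and take frames $h_n$. They tend to infinity because $\Phi$ is proper. After extraction,
\[
h_n/\|h_n\|\longrightarrow a,\qquad h_n^{-1}/\|h_n\|\longrightarrow a^*\qquad\text{in }\End(V),
\]
where $a^*$ is the symplectic adjoint of $a\neq0$. Since $aa^*=0$, the image of $a^*$ is isotropic. We distinguish two cases.

\begin{proof}[Proof when there is a free vector]
Choose a free vector $v_0$, of positive sign if possible, and let $s$ be its sign. If $s$ is negative, then $g=2$ because $q$ has only one negative direction on $F$, and there is no conifold point by Theorem \ref{thm:numbers}. Let $\mathcal C$ be the closure of $\R^*\Gamma_0v_0$ in $V\setminus\{0\}$. It consists of free vectors of sign $s$. We first show that $P$ meets $\mathcal C$.

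Choose $v'\in\mathcal C$ such that $v^-=a^*v'$ is non-zero. Every real Lagrangian through $v^-$ is a limit of real Lagrangians through $h_n^{-1}v'$. By Lemma \ref{lem:limits}(a), it is transverse to $F_\infty=F_\infty(\zeta_0)$. This has two consequences.

First, $F_\infty$ meets $(\im a^*)_\C$ trivially. Taking orthogonals, we get $F_\infty+(\ker a)_\C=V_\C$. Since $aF_\infty\subset P$, it follows that
\[
\im a\subset P.
\]

Second, $sq$ is positive definite on $F_\infty\cap(v^-)^\perp$, by Lemma \ref{lem:definite} and continuity. This implies that $v^-$ is not orthogonal to $V^{\mathrm{top}}$. If $s$ is positive, this follows from Lemma \ref{lem:limits}(c), as $q$ is negative on $E^2_\infty$. If $s$ is negative, it follows from Lemma \ref{lem:limits}(d). By Lemma \ref{lem:limits}(b), there is a limit $x=\lim h_n^{-1}v_n$, with $v_n\in\mathcal C$, such that $\omega(x,v^-)\neq0$. The vector
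\[
v=ax=\lim v_n/\|h_n\|
\]
satisfies $\omega(v,v')=\omega(x,v^-)\neq0$. It is therefore non-zero and belongs to $\mathcal C\cap P$.

We now have $P=\C v\oplus(P\cap v'^\perp)$. The second summand is the limit of $F(z_n)\cap v'^\perp$, so $sq\geq0$ on it. The vector $v$ is real and $P$ is Lagrangian, so $v$ is $q$-orthogonal to $P$. Hence $sq\geq0$ on $P$, and $sq\leq0$ on $\bar P$. On the other hand $\bar P\subset v^\perp$, and $sq$ is positive definite on $F(w)\cap v^\perp$. Thus $\bar P\cap F(w)=0$.
\end{proof}

\begin{proof}[Proof when there is no free vector]
By Theorem \ref{thm:numbers} there is no conifold point. So $g=2$ and Lemma \ref{lem:limits}(d) applies. We show that $P$ is the complexification of an element of $\Lambda$, which is enough.

After extraction, $h_n/\|h_n\|_U\to b$ in $\End(U)$, and $h_n^{-1}/\|h_n\|_U$ tends to the adjoint $b^*$. Let $u$ be a Pl\"ucker vector of $L\in\Lambda$ such that $b^*u\neq0$; such vectors exist by Lemma \ref{lem:span}. By Lemma \ref{lem:limits}(a),
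\begin{equation}\label{eq:avoid}
\la b\,\Omega_\infty(\zeta),u\ra\neq0\qquad\text{for all }\zeta\in\HH.
\end{equation}
In particular $b\,\Omega_\infty$ never vanishes. So $F\circ\iota_n$ converges to the holomorphic map $f=[b\,\Omega_\infty]$, and $P=f(\zeta_0)$.

Let $e^{\pm\mu_1},e^{\pm\mu_2}$ be the singular values of $h_n$ on $V$, with $\mu_1\geq\mu_2\geq0$. Those on $U$ are $1$ and $e^{\pm\mu_1\pm\mu_2}$. After extraction, one of the following occurs.
\begin{enumerate}
\item[(A)] $\mu_2\to\infty$. Then $b$ has rank one, and its image is the Pl\"ucker line of a real Lagrangian containing $\im a$. By Lemma \ref{lem:limits}(b), there is a limit $x=\lim h_n^{-1}u_n$, with $u_n$ in the cone over $\Lambda$, such that $bx\neq0$. Since $bx=\lim u_n/\|h_n\|_U$, we get $P\in\Lambda$.
\item[(B)] $\mu_2$ converges. Then $\im a$ is a line $\R v$, and $b$ has rank two, with image $v\wedge v^\perp$. So $f$ takes its values in the projective line $\ell_v$ of complex Lagrangians through $v$. It is not constant, by Lemma \ref{lem:limits}(d), and hence it is open. Moreover, $f$ omits $\pr_v(L)$ for every $L\in\Lambda$ with $v\notin L$. Indeed, such an $L$ is transverse to some Lagrangian through $v$, so \eqref{eq:avoid} applies to it, whereas $L$ meets $\pr_v(L)$.
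\end{enumerate}

It remains to exclude (B). Assume that it occurs. Since $\ker a^*=v^\perp$, the norms $\|\cdot\|_{z_n}$ converge, after rescaling, to the seminorm $|\omega(\cdot,v)|$. Let $S$ be the set of all limits of $F(z_n')$, where $(z_n')$ ranges over the sequences whose rescaled Hodge norms converge to this same seminorm. By a diagonal argument, $S$ is closed.

Any such sequence leaves every compact set, and its frames satisfy $\im a=\R v$. The alternative above applies to it. In case (A), its limit belongs to $\Lambda_v=\{L\in\Lambda:v\in L\}$. In case (B), its limit belongs to the open subset $f(\HH)$ of $\ell_v$. This subset is contained in $S$, because the sequences $\iota_n(\zeta)$ have the same frames. Hence $S\subset\ell_v$, and $S\setminus\Lambda_v$ is a non-empty open and closed subset of $\ell_v\setminus\Lambda_v$ that contains no point of $\pr_v(\Lambda)$.

Since $v$ is not free, $\Lambda_v$ is a proper closed subset of the real circle of $\ell_v$. So $\ell_v\setminus\Lambda_v$ is connected, and equals $S\setminus\Lambda_v$. It follows that $\pr_v(\Lambda)\subset\Lambda_v$. By Proposition \ref{prop:proj}, $v$ is free, a contradiction.
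\end{proof}

\subsection{Transversality at two points}

\begin{prop}\label{prop:opposed}
For all $z,w\in\hat Y$, we have $F(z)\cap\overline{F(w)}=0$.
\end{prop}

\begin{proof}
Let $Z\subset\hat Y\times\hat Y$ be the zero set of $\la\Omega(z),\overline{\Omega(w)}\ra$, and suppose that it is non-empty. It misses the diagonal. If the second factor is given the conjugate complex structure, $Z$ is therefore a $\Gamma_0$-invariant complex curve. It is symmetric in $z$ and $w$. By Proposition \ref{prop:acc}, its two projections to $\hat Y$ are proper. Their fibers are finite, since $\hat Y$ is not compact.

Let $C$ be the normalization of an irreducible component of $Z/\Gamma_0$. It comes with a finite holomorphic map $p_1:C\to Y$ and a finite antiholomorphic map $p_2:C\to Y$. We claim that $C$ has finite type. The image of $(p_1,p_2)$ is a closed curve in $Y\times Y$. Since both projections are proper, its closure in the product of the compactifications only adds pairs of punctures. By the Remmert--Stein theorem, this closure is an algebraic curve. Finally, $(\hat Y\times\hat Y)/\Gamma_0\to Y\times Y$ is a covering map, so $C$ is a finite unramified cover of the normalization of its image. This proves the claim.

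By construction, the pullbacks of the local system by $p_1$ and $p_2$ are equal. This local system is absolutely irreducible, since its monodromy group has finite index in $\Gamma_0$. It underlies two polarizable variations on $C$, whose components of index $j$ at $(z,w)$ are $E^j(z)$ and $\overline{E^j(w)}$ respectively. On an algebraic curve, an irreducible local system underlies at most one polarizable complex variation, up to a shift of the indices \cite[Proposition 1.13]{Del2}. Here the indices run from $0$ to $3$ in both cases, so $E^3(z)=\overline{E^3(w)}$. But $q$ is positive on the first space and negative on the second.
\end{proof}

This proves condition (iii) of Theorem \ref{thm:main}.

\subsection{A minimum principle}

Let $[\cdot,\cdot]$ be the opposite of the Hermitian form induced by $q$ on $\Lambda^gV_\C$. Thus $[\eps,\eps]=1$, $[\eps^+,\eps^+]=-1$ and $|[x,y]|=|\la x,\bar y\ra|$. Given two variations of our type on disks, with the same space $(V,\omega)$, we put
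\[
\kappa(z,w)=|[\eps_1(z),\eps_2(w)]|.
\]
When the two variations coincide, $\log\kappa^2$ is Calabi's diastasis.

\paragraph{A normal form}
Consider a variation near $0\in\C$, with $\theta\not\equiv0$. Choose an orthonormal basis of $F(0)$ with $e_1\in E^2$ and $e_2,\dots,e_g\in E^3$. Let $e_j^*$ be the multiple of $\bar e_j$ such that $\omega(e_j,e_j^*)=1$. Then
\[
\Omega(z)=\bigwedge_i\Big(e_i+\sum_j\tau_{ij}(z)\,e_j^*\Big)
\]
for a holomorphic symmetric matrix $\tau$ with $\tau(0)=0$. The hyperplane $E^3(z)\subset F(z)$ is the kernel of a linear form $(x_1,\dots,x_g)$, with $x_1=1$ and $x_j(0)=0$ for $j\geq2$. Griffiths transversality says that it lies in the kernel of $\tau'(z)$. If $\theta$ vanishes to order $k-1\geq0$ at $0$, we can choose the coordinate so that
\begin{equation}\label{eq:normal}
\tau_{11}=z^k,\qquad d\tau_{ij}=x_ix_j\,d(z^k).
\end{equation}
With $\eps=e_1\wedge\dots\wedge e_g$ and $\eps^+=e_1^*\wedge e_2\wedge\dots\wedge e_g$, this gives
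\begin{equation}\label{eq:taylor}
\Omega=\eps+z^k\eps^++O(z^{k+1}),\qquad\|\Omega\|^2=[\Omega,\Omega]=1-|z|^{2k}+O(|z|^{2k+1}).
\end{equation}

\begin{lem}\label{lem:min}
Consider two variations with $\theta\not\equiv0$. If $\kappa$ has a positive local minimum at $(0,0)$, then $\kappa(0,0)\geq1$.
\end{lem}

\begin{proof}
Put both variations in normal form, with exponents $k$ and $l$. The function $K(z,w)=[\Omega_1(z),\Omega_2(w)]$ is holomorphic in $(z,\bar w)$, and
\[
\log\kappa=\Rea\log K+\tfrac12|z|^{2k}+\tfrac12|w|^{2l}+O\big(|z|^{2k+1}+|w|^{2l+1}\big).
\]
In each monomial $z^i\bar w^j$ of $K$, and hence of $\log K$, the exponent $i$ is zero or at least $k$, and $j$ is zero or at least $l$. The coefficient of $z^k$ vanishes, since $\kappa(\cdot,0)$ has a minimum at $0$. Therefore the coefficient of $z^k\bar w^l$ in $\log K$ is
\[
c=[\eps_1^+,\eps_2^+]\,/\,[\eps_1,\eps_2].
\]
Choose $\psi$ such that $ce^{-il\psi}=-|c|$. Substitute $z=s^l$ and $w=e^{i\psi}s^k$, and take the mean over the circle $|s|=\delta$. The non-constant terms in $z$ alone or in $\bar w$ alone have mean zero. So the mean of $\log\kappa$ is
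\[
\log\kappa(0,0)+(1-|c|)\,\delta^{2kl}+o(\delta^{2kl}).
\]
Hence $|c|\leq1$, and $\kappa(0,0)\geq|[\eps_1^+,\eps_2^+]|\geq1$ by \eqref{eq:cosh}.
\end{proof}

\begin{prop}\label{prop:reverse}
For all $z,w\in\hat Y$, we have $|[\eps(z),\eps(w)]|\geq1$.
\end{prop}

\begin{proof}
Let $\kappa_0$ be the infimum of $\kappa$ on $\tilde Y\times\tilde Y$, and let $(z_n,w_n)$ be a minimizing sequence. Take frames $h_n$ and $h_n'$ along the two sequences, and put $\phi_n=h_n^{-1}h_n'$. The rescaled period maps converge to variations $\Phi_1$ and $\Phi_2$, with base points $\zeta_0$ and $\eta_0$. Near these points, choose convergent holomorphic frames $\Omega_{1,n}\to\Omega_1$ and $\Omega_{2,n}\to\Omega_2$ of their determinant lines. After extraction, $\phi_n/\|\phi_n\|_U\to b$ in $\End(U)$.

By Proposition \ref{prop:opposed}, the functions $\la\Omega_{1,n}(\zeta),\phi_n\overline{\Omega_{2,n}(\eta)}\ra$ have no zero. They are holomorphic in $(\zeta,\bar\eta)$. By Hurwitz's theorem, $\la\Omega_1,b\,\overline{\Omega_2}\ra$ vanishes either nowhere or identically. In the second case, we differentiate in $\zeta$ and in $\bar\eta$, using \eqref{eq:der} and the fact that $\theta\not\equiv0$ for both limits. This gives $\la\eps_1^+,b\,\overline{\eps_2^+}\ra\equiv0$, which contradicts \eqref{eq:cosh}.

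So $\kappa(z_n,w_n)/\|\phi_n\|_U$ has a positive limit. It follows that $\kappa_0>0$ and that $(\phi_n)$ is bounded in $G$. Let $\phi$ be a limit point. The function $\kappa$ attached to the pair $(\Phi_1,\phi\,\Phi_2)$ is at least $\kappa_0$, with equality at $(\zeta_0,\eta_0)$. Lemma \ref{lem:min} gives $\kappa_0\geq1$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}

We show that the variation on $Y$ is uniformizing. By Assumption \ref{as:cusp}, it suffices to show that $\theta$ has no zero on $\hat Y$. Suppose that the normal form \eqref{eq:normal} at some point has $k\geq2$, and let $\xi=e^{2\pi i/k}$.

If $x(\xi z)\equiv x(z)$, then \eqref{eq:normal} gives $\tau(\xi z)\equiv\tau(z)$. Since $x$ and $\tau$ determine the Hodge filtration, this contradicts the generic injectivity of $\Phi$. So $x(\xi z)-x(z)$ vanishes to a finite order $\nu$. By \eqref{eq:normal}, the matrix $\tau(\xi z)-\tau(z)$ vanishes to order $\nu+k$. Its $(1,1)$ entry is zero, and its entries with $i,j\geq2$ vanish to a higher order. Hence
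\[
\Omega(\xi z)-\Omega(z)=z^{\nu+k}\big(\eps'+O(z)\big),
\]
where $\eps'$ is a non-zero combination of the vectors obtained from $e_1\wedge\dots\wedge e_g$ by replacing either $e_1$ by $e_j^*$, or $e_j$ by $e_1^*$, with $j\geq2$.

The form $q$ is negative on both $e_1\in E^2$ and $e_j^*\in E^0$, and positive on both $e_j\in E^3$ and $e_1^*\in E^1$. So $[\cdot,\cdot]$ is positive definite on the plane spanned by $\eps$ and $\eps'$. For small $z\neq0$, it is then positive definite on the plane spanned by $\Omega(z)$ and $\Omega(\xi z)$. The Cauchy--Schwarz inequality gives $|[\eps(z),\eps(\xi z)]|<1$, which contradicts Proposition \ref{prop:reverse}. This proves (iv) and completes the proof of Theorem \ref{thm:main}. \qed

\begin{rem}
The surface $Y$ of (iv) can thus be taken to be the period curve. By Remark \ref{rem:faithful}, $\Gamma_0$ is then isomorphic to $\pi_1(Y)$.
\end{rem}

\section{Applications}

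We first assemble the classification for variations with a conifold point. We then make it explicit for hypergeometric equations, and finally return to compact K\"ahler bases.

\subsection{Variations with a conifold point}

\begin{thm}\label{thm:class}
Consider a variation of odd weight and rank $2g$, with Zariski dense monodromy and with a conifold point. Let $F$ be a non-zero proper step of its Hodge filtration. Equality holds in \eqref{eq:ineq} if and only if $F$ has rank $g$ and one of the following holds:
\begin{enumerate}
\item the weight is one;
\item the Hodge numbers are $(g-1,1,1,g-1)$ and, on a finite unramified cover, the variation is the pullback of a uniformizing one.
\end{enumerate}
\end{thm}

\begin{proof}
Necessity follows from Proposition \ref{prop:zerofree} and Theorems \ref{thm:numbers} and \ref{thm:main}. Sufficiency was shown in Subsection \ref{sec:suff}.
\end{proof}

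\begin{cor}
The inequality \eqref{eq:ineq} is strict for every non-zero proper step of the Hodge filtration in the following cases:
\begin{enumerate}
\item the vanishing cohomology of a Lefschetz pencil with fibers of dimension $2m-1$, if $h^{m,m-1}\geq2$ and $h^{m+1,m-2}\geq1$ on it;
\item a family of Calabi--Yau threefolds with $h^{2,1}\geq2$, with Zariski dense monodromy and with a conifold point;
\item the hypergeometric variation of the Dwork family, in any odd dimension at least five.
\end{enumerate}
\end{cor}

\begin{proof}
In the first and third cases, there is a local monodromy that is a transvection, and Zariski density is proved in \cite[\S4.4]{Del1} and \cite{BH} respectively. In the third case, there are at least six non-zero Hodge numbers. In each case, the Hodge numbers are excluded by Theorem \ref{thm:class}.
\end{proof}

The same holds for the seventeen thin hypergeometric groups of rank six with maximally unipotent monodromy found in \cite{BDN}. So thinness does not imply the equality for variations of Calabi--Yau type. Strict inequalities with non-lattice monodromy in orthogonal groups appear in \cite{YZ}.

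\subsection{The hypergeometric equation}

Let $X=\P^1\setminus\{0,1,\infty\}$, so that $\chi=1$. Let $g\geq2$, and let $\alpha_1\leq\dots\leq\alpha_g$ and $\beta_1\leq\dots\leq\beta_g$ be real numbers in $[0,\frac12]$, with $\alpha_i\neq\beta_j$ for all $i,j$. Consider the hypergeometric local system whose monodromies $T_0$ and $T_\infty$ have eigenvalues $e^{\pm2\pi i\alpha_j}$ and $e^{\pm2\pi i\beta_j}$. Exchanging $0$ and $\infty$ if necessary, we assume that $\alpha_1<\beta_1$.

By \cite{BH}, this local system is real and symplectic, $T_1$ is a transvection, and $T_0$, $T_\infty$ have one Jordan block for each eigenvalue. We assume that the monodromy is Zariski dense, which holds as soon as it is primitive.

The local system underlies a variation, whose invariants were computed by Fedorov \cite{Fed}; see also \cite{Fou}. The rule is the following. Go around $\R/\Z$, moving one level up at each exponent $\pm\alpha_j$ and one level down at each exponent $\pm\beta_j$. The bundles $E^p$ correspond, in order, to the pairs of consecutive levels. The rank of $E^p$ is the number of upward steps between its two levels. Modulo $1$ and up to one common sign, its parabolic weights at $0$ are the opposites of the exponents of these upward steps, and its weights at $\infty$ are the exponents of the downward steps. The weights at $1$ are zero.

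\begin{defn}
A list $0\leq x_1\leq\dots\leq x_g$ is \emph{admissible} if $x_1=0$, or if $x_1=1/2n$ for an integer $n$ and the $x_j$ are distinct odd multiples of $x_1$.
\end{defn}

\begin{thm}\label{thm:hyp}
Assume that the weight is not one. Equality holds in \eqref{eq:ineq} for some non-zero proper step of the Hodge filtration if and only if
\begin{equation}\label{eq:inter}
\alpha_{j+1}<\beta_j\quad(1\leq j\leq g-1),\qquad\beta_j<\alpha_{j+2}\quad(1\leq j\leq g-2),
\end{equation}
and the lists $(\alpha_1,\dots,\alpha_g)$ and $(\frac12-\beta_g,\dots,\frac12-\beta_1)$ are both admissible. The equality then reads
\[
\lambda_1+\dots+\lambda_g=2\sum_{j=1}^g(\beta_j-\alpha_j).
\]
\end{thm}

\begin{proof}
By the rule above, \eqref{eq:inter} means that the Hodge numbers are $(g-1,1,1,g-1)$. By Theorem \ref{thm:class}, we may assume this, and take $F=F^2$.

\emph{Degrees.} Put $\Sigma=\sum_{j<g}(\beta_j-\alpha_{j+1})$, which lies in $(0,\frac12]$. Up to logarithms, $\|\theta\|$ behaves like $|z|^{\delta_0}$ at $0$ and like $|z|^{-\delta_\infty}$ at $\infty$, with $\delta_0,\delta_\infty\geq0$. For one sign $\sigma$, we have modulo $1$
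\[
\deg E^3\equiv\sigma\Sigma,\quad\deg E^2\equiv\sigma(\beta_g-\alpha_1),\quad\delta_0\equiv2\sigma\alpha_1,\quad\delta_\infty\equiv-2\sigma\beta_g.
\]
If $\nu$ is the number of zeros of $\theta$ in $X$, then $2\deg E^2=1-\delta_0-\delta_\infty-\nu$.

The Kodaira--Spencer map of $E^3$ has no pole at $1$, since $N$ kills the limit of $F^3$ there. Dividing it by $dz/z$ gives a non-zero parabolic map $E^3\to E^2$. Its kernel is a Higgs subbundle, and so has non-positive degree \cite{Sim}. As $F^3$ is not flat, we get
\[
0<\deg E^3\leq\deg E^2\leq\tfrac12.
\]
Hence $\sigma=1$, unless $\Sigma=\frac12$. In the latter case $\alpha_1=0$, $\beta_g=\frac12$ and the sign is irrelevant. Therefore
\[
\deg F=\sum_j(\beta_j-\alpha_j),\qquad\nu=0,\qquad\delta_0=2\alpha_1,\qquad\delta_\infty=1-2\beta_g.
\]

\emph{Sufficiency.} Suppose that both lists are admissible. At $0$, either $\delta_0=0$, or $\delta_0=1/n$ and $T_0$ has order $n$ modulo $\pm1$. The same holds at $\infty$. Take a torsion-free normal subgroup $\Gamma_0\subset\Gamma$ of finite index, and the cover of $X$ attached to $\Gamma\cap(\pm\Gamma_0)$. On this cover, twist the variation by the sign character, so that its monodromy group becomes $\Gamma_0$. Above a point with $\delta=1/n$, the cover has ramification index $n$. The twisted variation extends there, and $\theta$ does not vanish. The extended variation is uniformizing, so condition (iv) of Theorem \ref{thm:main} holds.

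\emph{Necessity.} Suppose that equality holds. We treat the point $0$; the argument at $\infty$ is the same, with $-T_\infty$ in place of $T_0$. If $T_0$ has infinite order, then $N\neq0$ since $\Gamma$ is discrete. Lemma \ref{lem:cusp} gives $\delta_0=0$, that is, $\alpha_1=0$.

Now let $T_0$ have finite order, so that the $\alpha_j$ are positive and distinct. The image of $\Gamma$ in $G/\pm1$ acts on the curve $\hat Y$ of Subsection \ref{sec:period}. The action is faithful, since the lines $\det F(z)$ span $U_\C$. The quotient is a hyperbolic orbifold. Its compactification is the target of a non-constant holomorphic map $\varphi$ from $\P^1$, of some degree $d$. It is therefore a sphere with at least three special points, that is, cone points or punctures.

The point $y_1=\varphi(1)$ is a puncture. Let $o$ be the order of $y_0=\varphi(0)$, and let $e$ be the ramification index of $\varphi$ at $0$. Since $\theta$ has no zero on $\hat Y$, we have $e/o=\delta_0<1$. At a point of $X$, the ramification index is a multiple of the order of its image.

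We claim that $e$ divides $o$. If not, then $2\leq e<o$. Let $y_2$ be a third special point. All the points above $y_0$ and $y_2$, except possibly $\infty$, have index at least $2$, so there are at most $d$ of them. By the Riemann--Hurwitz formula, there are at least $d+2$ points above $y_0,y_1,y_2$. So the fiber above $y_1$ is $\{1,\infty\}$, and all the indices above $y_0$ and $y_2$ equal $2$. Since $o\geq3$, the fiber above $y_0$ is $\{0\}$, and $d=2$. Then $T_\infty$ is conjugate to $\pm T_1$. This is impossible, because $T_1$ has several Jordan blocks.

Hence $2\alpha_1=1/n$ with $n=o/e$. The element $T_0$ acts on $\hat Y$ as a rotation of order $n$, so $T_0^n=\pm1$. As $e^{2\pi in\alpha_1}=-1$, we get $T_0^n=-1$, and every $2n\alpha_j$ is odd.
\end{proof}

\begin{exa}
Take $g=2$, $\alpha=(0,0)$ and $\beta=(\mu_1,\mu_2)$, with $0<\mu_1\leq\mu_2\leq\frac12$. Then $\lambda_1+\lambda_2=2(\mu_1+\mu_2)$ if and only if
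\[
\mu_2=\frac12\qquad\text{or}\qquad(\mu_1,\mu_2)=\Big(\frac{n-l}{2n},\frac{n-1}{2n}\Big)\quad\text{with $l$ odd and }3\leq l<n.
\]
These parameters were found by Filip \cite{Fil}, and the theorem shows that there are no others. On numerical grounds, the equality was expected in \cite[\S6]{EKMZ} on a two-dimensional region of parameters. The set where it holds has in fact empty interior.
\end{exa}

\subsection{Compact K\"ahler manifolds}

We end with the setting of \cite{DD}, where the exponents are those of the Brownian motion and the degree is normalized by the volume.

\begin{cor}
Let $X$ be a compact K\"ahler manifold carrying a variation of type $(1,1,1,1)$ with Zariski dense monodromy. Then $\lambda_1+\lambda_2=\pi\deg F^2$ if and only if, on a finite cover, the variation is the pullback of a uniformizing variation on a compact curve.
\end{cor}

\begin{proof}
Apply the criterion of \cite[\S3]{DD} to the strongly irreducible flat bundle $U_\C$ and to the hyperplane subbundle defined by $\Omega$. It says that equality holds if and only if a non-empty closed invariant subset of $\P(U_\C)$ avoids these hyperplanes, that is, if and only if there is a zero-free vector. By Subsection \ref{sec:suff}, a pullback of a uniformizing variation has one.

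Conversely, if there is a zero-free vector, then $\Gamma$ is discrete as in Subsection \ref{sec:period}. The horizontal distribution of $D$ has rank two and is nowhere integrable, so the period map has rank one. A finite cover of $X$ thus maps onto the normalization $Y$ of a compact curve in $\Gamma_0\backslash D$. The variation on $Y$ has a zero-free vector, and Section \ref{sec:converse} shows that it is uniformizing.
\end{proof}

\end{document}
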